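\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\Hom}{\mathtt{Hom}}
\newcommand{\End}{\mathtt{End}}
\newcommand{\Ker}{\mathtt{Ker}}
\newcommand{\len}{\mathtt{length}}
\newcommand{\rk}{\mathtt{rk}}

\begin{document}

\title{Stably Free Ideals and Noncommutative Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Projective modules over a commutative domain $A$ can be very complicated, but in rank one they obey a cancellation law. For a nonzero ideal $J$ of $A$, the following conditions are equivalent:
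\begin{enumerate}
\item $J$ is free;
\item $J\oplus A\cong A\oplus A$;
\item $J$ is stably free, i.e.\ $J\oplus A^m\cong A^{m+1}$ for some $m$.
\end{enumerate}
Only $(3)\Rightarrow(1)$ needs an argument, and it is enough to take top exterior powers.

Over a noncommutative ring this argument is not available, and its conclusion often fails. Non-free stably free right ideals were found by Webber \cite{W} in the Weyl algebras, by Ojanguren and Sridharan \cite{OS} in polynomial rings over division rings, and by Artamonov \cite{Ar} and Lewin \cite{L} in group rings of solvable groups. For the first Weyl algebra the failure is on a large scale: all its right ideals are stably free, and their isomorphism classes form the Calogero-Moser varieties, whose dimensions are unbounded (see \cite{BW}). These examples lead to the following question: {\it Does every noncommutative Noetherian domain, finitely generated over $\C$, have a stably free right ideal which is not free?}

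Up to now the answer has been obtained one class of algebras at a time. The most general construction is that of Stafford \cite{S4}. It applies to Ore extensions satisfying a comaximality condition and, in particular, settles the case of enveloping algebras. It has since been adapted to crossed products \cite{IW} and to down-up algebras \cite{GaS}. In these papers one starts from a skew polynomial or crossed product structure, uses it to write down a unimodular pair, and compares degrees to see that the kernel of the pair is not free. A general domain offers neither the pair nor the degree.

In this paper we show that the answer is affirmative for all domains of finite Krull dimension\footnote{In the sense of Gabriel and Rentschler. In infinite Krull dimension we have only the partial answer given by Theorem~\ref{Tover}.}. No grading, filtration or homological regularity is assumed. Moreover, as for the Weyl algebra, the non-free ideals always occur in families of arbitrarily large dimension. To be precise, let $A$ be such a domain and let $n\geq 1$. We find elements $f,b_1,\ldots,b_n\in A$ such that the right ideals
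$$
J_t=\{\,x\in A\ :\ (1+t_1b_1+\ldots+t_nb_n)\,x\in fA\,\}\ ,\quad t\in\C^n\ ,
$$
satisfy $J_t\oplus A\cong A\oplus A$ for {\it every} $t$, while each isomorphism class occurs among them at most countably many times (Theorem~\ref{Tmain}). Consequently, {\it a finitely generated complex Noetherian domain of finite Krull dimension is commutative if and only if all its stably free right ideals are free.} The same holds for domains with a polynomial identity, Noetherian or not, and $\C$ may be replaced by any uncountable algebraically closed field.

The idea is to study an ideal through its quotient, and to consider a whole family of ideals at once. All the quotients $A/J_t$ are isomorphic to one torsion module $M=A/fA$; what varies with $t$ is a cyclic vector in $M$. As this vector moves in a finite-dimensional space, the ideals $J_t$ have a nonzero element $z$ in common. A generator of $J_t$ would be a left divisor of $z$, and by a result of Bell, Heinle and Levandovskyy \cite{BHL} there are only countably many of these, up to scalars. It therefore suffices to make the $J_t$ {\it distinct} as subsets of $A$. Most of our work goes into producing enough cyclic vectors with distinct annihilators. We do this in two quite different ways, according to whether or not $A$ is algebraic over the centre of its quotient division ring.

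The paper is arranged as follows. Section~\ref{Spre} collects some elementary lemmas. In Section~\ref{Sfam} we axiomatize the families we are looking for and count their isomorphism classes. Section~\ref{Sgen} deals with generators of torsion modules, and Section~\ref{Sex} contains the two constructions. In Section~\ref{Smain} we deduce the main results and discuss their hypotheses.

\section{Domains of Countable Dimension}
\label{Spre}
In this section we fix notation and prove three lemmas. None of them is new, but the proofs are short and we include them.

Throughout, $k$ is an uncountable algebraically closed field of any characteristic. Algebras are associative unital $k$-algebras, modules over $A$ are right modules, and an {\it ideal} is two-sided unless it is called a right ideal. ``Countable'' means finite or countably infinite; thus every finitely generated algebra has countable dimension. We refer to \cite{MR} for the standard facts about Ore domains, Goldie quotient rings and Krull dimension.

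\subsection{Divisors and eigenvalues}
The first lemma is due to Bell, Heinle and Levandovskyy (see \cite{BHL}, Section~3), who state it for finite-dimensional subspaces.

\begin{lemma}
\label{Ldiv}
Let $D$ be a domain over $k$, let $V,W\subseteq D$ be subspaces of countable dimension, and let $0\neq z\in D$. There are only countably many lines $kv\subseteq V$ such that $z\in vW$. If $V$ and $W$ are finite-dimensional, there are finitely many.
\end{lemma}
\begin{proof}
Both $V$ and $W$ are increasing unions of sequences of finite-dimensional subspaces, so we need only prove the last statement. The set
$$
Y:=\{\,(kv,kw)\in\PP(V)\times\PP(W)\ :\ vw\in kz\,\}
$$
is Zariski closed. Choose a linear form $\lambda$ on $D$ with $\lambda(z)=1$. Since $D$ is a domain, the bilinear form $\lambda(vw)$ vanishes nowhere on $Y$. Under the Segre embedding, $Y$ is therefore a projective variety disjoint from a hyperplane. Hence $Y$ is finite.
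\end{proof}

The second lemma is a form of Amitsur's counting argument \cite{Am}.

\begin{lemma}
\label{Leig}
Let $X$ be a $k[T]$-module of countable dimension over $k$, and let $Y$ be a submodule. For all but countably many $\alpha\in k$, we have
\begin{equation}
\label{pure}
Y\cap(T-\alpha)X=(T-\alpha)Y\ .
\end{equation}
In particular, if $y_1,\ldots,y_s\in X$ are linearly independent over $k[T]$, then for all but countably many $\alpha$ their classes in $X/(T-\alpha)X$ are linearly independent over $k$.
\end{lemma}
\begin{proof}
Eigenvectors with distinct eigenvalues are independent, so $T$ has only countably many eigenvalues on $X/Y$. Every other $\alpha$ satisfies \eqref{pure}. For the second statement take $Y=\bigoplus k[T]\,y_i$.
\end{proof}

\subsection{The centre of the quotient ring}
From now on, $A$ denotes a right Ore domain of countable dimension, $Q$ its quotient division ring, and $Z$ the centre of $Q$. Recall that right Noetherian domains are right Ore. By Posner's theorem, so are domains with a polynomial identity, and for these $\dim_ZQ<\infty$.

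We will use the Ore condition in the following form: finitely many nonzero right $A$-submodules of $Q$ have nonzero intersection. It implies that for a nonzero ideal $B\subseteq A$ and $\zeta_0,\ldots,\zeta_m\in Z$,
\begin{equation}
\label{denom}
\{\,x\in B\ :\ \zeta_i\,x\in B\ \mbox{for all}\ i\,\}\ \ \mbox{is a nonzero ideal of}\ A\ .
\end{equation}
Note also that every $a\in A\setminus k$ is transcendental over $k$. We will regard $A$ as a torsion-free $k[a]$-module, and $Q$ as a vector space over $k(a)$, always by {\it left} multiplication.

The third lemma is a familiar device from the theory of generalized identities (cf.\ \cite{Ma}).

\begin{lemma}
\label{Lcen}
Let $U\subseteq Q^m$ be a nonzero additive subgroup, stable under left multiplication by $A$ and right multiplication by $Q$. Then $U\cap Z^m\neq0$.
\end{lemma}
\begin{proof}
Take $0\neq v\in U$ with the least number of nonzero entries, and scale it on the right so that one entry is $1$. For $y\in A$, the vector $yv-vy\in U$ has fewer nonzero entries than $v$, and so is zero. Thus the entries of $v$ commute with $A$, and hence with $Q$.
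\end{proof}

\section{Unimodular Families}
\label{Sfam}
Here we isolate the properties that we require of a family of right ideals. Neither of them refers to isomorphisms; nevertheless, as we will see, together they force almost all members of the family to be non-free.

\subsection{Axioms}
Given $f,b_1,\ldots,b_n\in A$ with $f\neq0$, and $t\in k^n$, we write
\begin{equation}
\label{gJ}
g_t:=1+t_1b_1+\ldots+t_nb_n\ ,\qquad J_t:=\{\,x\in A\ :\ g_t\,x\in fA\,\}\ .
\end{equation}

\begin{definition}
\label{Dfam}
We call $(f;b_1,\ldots,b_n)$ a {\it unimodular family} of dimension $n$ if it satisfies the following two axioms.
\begin{itemize}
\item {\it Unimodularity:}
\begin{equation}
\label{ax1}
fA+g_tA=A\quad\mbox{for all}\ t\in k^n\ .
\end{equation}
\item {\it Separation:}
\begin{equation}
\label{ax2}
J_t\neq J_{t'}\quad\mbox{whenever}\ t\neq t'\ .
\end{equation}
\end{itemize}
\end{definition}

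\noindent
We record three simple observations.

1. Let $M:=A/fA$, and write $\bar x$ for the class of $x\in A$ in $M$. Then $J_t$ is the annihilator of $\bar g_t$. The axioms say that the $\bar g_t$ are cyclic vectors of $M$ with pairwise distinct annihilators.

2. By \eqref{ax1}, the map $A^2\to A$, $(x,y)\mapsto fx+g_ty$, is a split epimorphism. As $f\neq 0$, the second projection identifies its kernel with $J_t$. Hence
\begin{equation}
\label{stfree}
J_t\oplus A\cong A\oplus A\ .
\end{equation}

3. By the Ore condition, there is a nonzero $z\in fA$ such that $b_iz\in fA$ for all $i$. Thus
\begin{equation}
\label{common}
0\neq z\in J_t\quad\mbox{for all}\ t\in k^n\ .
\end{equation}

\subsection{Isomorphism classes}
The last observation allows us to bring in Lemma~\ref{Ldiv}.

\begin{proposition}
\label{Piso}
For a unimodular family and any $s\in k^n$, there are only countably many $t\in k^n$ such that $J_t\cong J_s$.
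\end{proposition}
\begin{proof}
Take $z$ as in \eqref{common} and put $V:=\{q\in Q: qJ_s\subseteq A\}$. Since $V\subseteq Az^{-1}$, this space has countable dimension. An isomorphism $J_s\to J_t$ extends to a right $Q$-linear automorphism of $Q$, and so is left multiplication by some $q\in V$. Then $z\in J_t=qJ_s$. By Lemma~\ref{Ldiv}, applied with $D=Q$ and $W=J_s$, there are countably many possibilities for the line $kq$. This line determines $J_t$, and $J_t$ determines $t$ by \eqref{ax2}.
\end{proof}

\section{Generators of Torsion Modules}
\label{Sgen}
In this section $A$ is right Noetherian of finite Krull dimension $d$. Our aim is to show that a module which is small enough at a given set of prime ideals behaves there like a cyclic one. The general plan, a descending induction on dimension in which one generator is corrected with the help of the annihilator of another, goes back to Stafford's work on the stable range and Forster-Swan theorems \cite{S1,S3}. The bounds of those papers grow with $d$, whereas we need a single generator\footnote{For the Weyl algebras, cyclicity of finitely generated torsion modules was conjectured in \cite{S2} and has recently been proved in \cite{AMP}. We do not use that result.}. We will get it by making each correction with a general scalar coefficient.

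All $A$-modules in this section, other than the $E_{P,j}$ below and their submodules, are finitely generated.

\subsection{A dimension function}
Recall that a module is {\it $j$-critical} if it has Krull dimension $j$ and all its proper quotients have smaller dimension. Every nonzero module has a critical submodule, and nonzero submodules of a $j$-critical module are $j$-critical (see \cite{MR}, Section~6.2).

We say that a module has {\it type} $(P,j)$ if it is $j$-critical and all its nonzero submodules have annihilator $P$. The ideal $P$ is then prime. Inside a critical module, a nonzero submodule whose annihilator is maximal has a type, and so do its nonzero cyclic submodules. By the ascending chain condition, every module therefore has a finite filtration whose factors are cyclic and have types. We call such a filtration {\it standard}.

For a prime $P$ and $j\geq0$, take one module from each isomorphism class of cyclic modules of type $(P,j)$. Let $E_{P,j}$ be the injective hull of their direct sum {\it over the ring $A/P$}. (It is zero if there are no such modules.) Put
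$$
H_{P,j}(X):=\Hom_A(X,\,E_{P,j})=\Hom_A(X/XP,\,E_{P,j})\ .
$$
This is a left module over $\End_A(E_{P,j})$, and its length will be taken over that algebra. The functor $H_{P,j}$ is exact on $A/P$-modules.

Every nonzero submodule of $E_{P,j}$ contains a submodule of type $(P,j)$, and so has annihilator $P$. Indeed, it meets the above direct sum, and a nonzero element of minimal support in the intersection generates a module which embeds in one of the summands. Now let $C$ have type $(P',j')$ and let $\phi:C\to E_{P,j}$ be nonzero. The image of $\phi$ has annihilator $P$ and Krull dimension at least $j$. Therefore
\begin{equation}
\label{maps}
P'\subseteq P\,;\quad\mbox{and if}\ j'\leq j,\ \mbox{then}\ \phi\ \mbox{is injective and}\ P'=P\ .
\end{equation}

Fix a set $\U$ of primes which is {\it closed downwards}: every prime contained in a member of $\U$ belongs to $\U$. Let $\delta(X)$ be the largest $j$ such that $H_{P,j}(X)\neq0$ for some $P\in\U$, with $\delta(X):=-1$ if there is none. Put also
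$$
\ell_j(X):=\sum_{P\in\U}\len\,H_{P,j}(X)\ .
$$
Clearly $\delta(X)\leq d$, and $\delta$ does not increase on passing to a quotient. By exactness of $H_{P,j}$ on $A/P$-modules,
\begin{equation}
\label{factor}
\mbox{if}\ P\in\U\ \mbox{and}\ X/XP\ \mbox{has a subquotient of type}\ (P,j),\ \mbox{then}\ j\leq\delta(X)\ .
\end{equation}

\begin{lemma}
\label{Ldim}
$(a)$ If $j\geq0$ and $\delta(X)\leq j$, then $\ell_j(X)<\infty$.

$(b)$ If $\delta(X)=-1$, then $X$ has no simple quotient with annihilator in $\U$. If in addition $0\in\U$, then $X$ has nonzero annihilator.
\end{lemma}
\begin{proof}
$(a)$ For $P\in\U$, consider a standard filtration of $X/XP$, with factors $C_i$ of types $(P_i,j_i)$. We have $P_i\supseteq P$. If $P_i\neq P$, then $H_{P,j}(C_i)=0$ by \eqref{maps}. If $P_i=P$, then $j_i\leq j$ by \eqref{factor}, so every nonzero element of $H_{P,j}(C_i)$ is an injective map. Such an element generates $H_{P,j}(C_i)$, because $E_{P,j}$ is injective over $A/P$. Thus each $H_{P,j}(C_i)$ is zero or simple, and $H_{P,j}(X)$ has finite length.

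It remains to see that $\Pi:=\{P'\in\U: H_{P',j}(X)\neq0\}$ is finite. Suppose not, and let $P$ be maximal among the primes contained in infinitely many members of $\Pi$ (the zero ideal is one such prime). Then $P\in\U$; we keep the above notation for a standard filtration of $X/XP$. Each $P_i\neq P$ lies in only finitely many members of $\Pi$. So there is $P'\in\Pi$ which contains $P$ strictly and contains no $P_i\neq P$. A nonzero map $X\to E_{P',j}$ factors through $X/XP$. Restricted to the first term of the filtration on which it does not vanish, it induces a nonzero map $C_i\to E_{P',j}$. By \eqref{maps}, $P_i\subseteq P'$, whence $P_i=P$ and $j_i\leq j$. The second part of \eqref{maps} now gives $P'=P$, a contradiction.

$(b)$ A simple module with annihilator $P$ has type $(P,0)$ and embeds in $E_{P,0}$. This proves the first claim. If $0\in\U$, then by \eqref{factor} all factors in a standard filtration of $X$ have nonzero annihilators. Their product, in a suitable order, kills $X$, and it is nonzero since $A$ is a domain.
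\end{proof}

\subsection{Pencils}
To make $\ell_j$ decrease we will use the following piece of linear algebra.

\begin{lemma}
\label{Lpen}
Let $\sigma,\rho:H\to E$ be homomorphisms of modules over a $k$-algebra, and put $K_t:=\Ker(\sigma+t\rho)$ for $t\in k$. Assume that $\sum_{t\in k}K_t$ has finite length. Then, for all but finitely many $t$,
$$
\len\,K_t\ \leq\ \len\,K_0\ ,
$$
and the inequality is strict if $\rho(K_0)\not\subseteq\sigma(H)$.
\end{lemma}
\begin{proof}
Write $L:=\sum_{t\neq0}K_t=K_{t_1}+\ldots+K_{t_s}$ with all $t_i\neq0$. On $K_{t_i}$ we have $\rho=-t_i^{-1}\sigma$ and $\sigma+t\rho=(1-t/t_i)\,\sigma$. Hence $\rho(L)=\sigma(L)=(\sigma+t\rho)(L)$ whenever $t\notin\{0,t_1,\ldots,t_s\}$. For these $t$ we get
$$
\len\,K_t=\len\,L-\len\,\sigma(L)=\len\,(L\cap K_0)\ .
$$
If $\rho(K_0)\not\subseteq\sigma(H)$, then $K_0\not\subseteq L$, because $\rho(L)=\sigma(L)$.
\end{proof}

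\subsection{Extension of tuples}
For a module $M$ and $\bu\in M^r$, let
$$
F(\bu):=M^r/\bu A
$$
be the quotient of $M^r$ by the {\it cyclic} submodule generated by $\bu$. We allow $r=0$, in which case $F(\bu)=0$.

\begin{proposition}
\label{Pgen}
Let $M$ be a module, $N>d$ an integer and $I$ an ideal with $MI\neq0$. Assume that for every $P\in\U$
\begin{equation}
\label{small}
I\not\subseteq P\ ,\quad\mbox{and}\quad A/P\ \mbox{does not embed in}\ (M/MP)^N\ .
\end{equation}
Let $1\leq r\leq N-d$, and let $\bu\in M^{r-1}$ satisfy $\delta(F(\bu))=-1$. Then there is $m\in MI$ such that $\delta(F(\bu,m))=-1$.
\end{proposition}
\begin{proof}
We prove the following statement by descending induction on $j=d+1,\,d,\ldots,0$.

\smallskip
\noindent
$(\ast_j)$\ {\it Let $1\leq r\leq N-d+j$, let $\bu\in M^{r-1}$ satisfy $\delta(F(\bu))<j$, and let $W$ be a proper subspace of $MI$. Then there is $m\in MI\setminus W$ with $\delta(F(\bu,m))<j$.}
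\smallskip

\noindent
The statement $(\ast_{d+1})$ is trivial, and $(\ast_0)$ with $W=0$ gives the proposition.

Let $0\leq j\leq d$, assume $(\ast_{j+1})$, and take $r,\bu,W$ as in $(\ast_j)$. By $(\ast_{j+1})$ there are elements $m\in MI\setminus W$ with $\delta(F(\bu,m))\leq j$. For each of them $\ell_j(F(\bu,m))$ is finite, by Lemma~\ref{Ldim}$(a)$. We choose $m$ so that this number is minimal, and claim that it is then zero, which proves $(\ast_j)$.

Suppose it is not. Then, for some $P\in\U$, there is a nonzero map
$$
\theta=(\psi,\phi):\ M^{r-1}\oplus M\to E_{P,j}\quad\mbox{with}\quad\theta(\bu,m)=0\ .
$$
Here $\phi\neq0$, for otherwise $\psi$ would be a nonzero element of $H_{P,j}(F(\bu))$. Let $\ga$ be the annihilator in $A$ of the class of $(\bu,m)$ in $(M/MP)^r$. This right ideal contains $P$, and the inclusion is strict by \eqref{small}, since $r\leq N$. As $P$ is prime, $I\ga\not\subseteq P$. But $\phi(M)$ has annihilator $P$, so $\phi(MI)\,\ga\neq0$. Thus
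$$
W':=\{\,x\in MI\ :\ \phi(x)\,\ga=0\,\}
$$
is a proper subspace of $MI$. Applying $(\ast_{j+1})$ to the tuple $(\bu,m)$, with $r+1$ in place of $r$, we find $m'\in MI\setminus W'$ such that $G:=F(\bu,m,m')$ has $\delta(G)\leq j$. In particular, $\ell_j(G)<\infty$.

For $t\in k$ put $F_t:=F(\bu,\,m+tm')$. The map $M^{r+1}\to M^r$, $(\boldsymbol{x},y,y')\mapsto(\boldsymbol{x},\,y+ty')$, makes $F_t$ a quotient of $G$. Hence $\delta(F_t)\leq j$.

To estimate $\ell_j(F_t)$, fix $P'\in\U$ and set $H:=H_{P',j}(M^r)$. Let $\sigma,\rho:H\to E_{P',j}$ be evaluation at $(\bu,m)$ and at $(0,m')$ respectively. Then
$$
K_t:=\Ker(\sigma+t\rho)=H_{P',j}(F_t)\ .
$$
If $(\psi',\phi')\in K_t$, then $(\psi',\phi',t\phi')\in H_{P',j}(G)$. So all the $K_t$ lie in the image of the map $H_{P',j}(G)\to H$ which forgets the last component. This image has finite length, and it vanishes for all but finitely many $P'$. By Lemma~\ref{Lpen}, outside a finite set of values of $t$ we have $\len\,K_t\leq\len\,K_0$ for all $P'\in\U$ simultaneously.

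For $P'=P$ the inequality is strict. Indeed, every element of $\sigma(H)$ is then killed by $\ga$, whereas $\theta\in K_0$ and $\rho(\theta)=\phi(m')$ is not killed by $\ga$. We conclude that $\ell_j(F_t)<\ell_j(F_0)$ for all but finitely many $t$. Since $m\notin W$, the element $m+tm'$ lies in $W$ for at most one $t$. This contradicts the choice of $m$.
\end{proof}

\section{Existence}
\label{Sex}
We now construct unimodular families. If $A$ is algebraic over $Z$, every nonzero right ideal contains a nonzero ideal, and this leads to an explicit formula which needs no chain condition. Otherwise $A$ has faithful modules of the form $A/fA$, and we apply Proposition~\ref{Pgen} to them. The two constructions together prove the following theorem.

\begin{theorem}
\label{Tex}
Let $A$ be a noncommutative domain of countable dimension over $k$. Assume that $A$ is right Noetherian of finite Krull dimension, or that $A$ satisfies a polynomial identity. Then there is $a\in A\setminus k$ with the following property: for every $n\geq1$ and all but countably many $\alpha\in k$, there is a unimodular family of dimension $n$ with $f=a-\alpha$.
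\end{theorem}

\subsection{The algebraic case}
Assume that every element of $A$ is algebraic over $Z$. This is so, in particular, if $A$ satisfies a polynomial identity. We begin by showing that every ideal contains many elements commuting with a given one.

\begin{lemma}
\label{Lcom}
Let $a\in A\setminus k$, and let $B$ be a nonzero ideal of $A$. Then the $k[a]$-module $C:=\{z\in B: az=za\}$ has infinite rank.
\end{lemma}
\begin{proof}
Let $p(T)=\sum_{l=0}^m\zeta_lT^l$, with $\zeta_m=1$, be the minimal polynomial of $a$ over $Z$. For $x\in Q$ put
$$
\tau(x):=\sum_{i=0}^{m-1}a^i\,x\,u_i\ ,\quad\mbox{where}\quad u_i:=\sum_{j=0}^{m-1-i}\zeta_{i+j+1}\,a^j\ .
$$
The sum $a\,\tau(x)-\tau(x)\,a$ telescopes to $p(a)\,x-x\,p(a)=0$. Hence $\tau(B')\subseteq C$, where $B'$ is the nonzero ideal \eqref{denom}.

Suppose that $C$ has finite rank. Let $U$ be the set of those $(v_0,\ldots,v_{m-1})\in Q^m$ for which the map $x\mapsto\sum a^ixv_i$ takes $B'$ into a finite-dimensional $k(a)$-subspace of $Q$. Then $U$ is an additive subgroup, stable under right multiplication by $Q$ and, since $B'A\subseteq B'$, under left multiplication by $A$. It contains the vector $(u_i)$, which is nonzero because $u_{m-1}=1$. By Lemma~\ref{Lcen}, $U$ contains a nonzero vector $(v_i)$ with central entries. The corresponding map is left multiplication by $h:=\sum v_ia^i$. Here $h$ commutes with $a$, and $h\neq0$ by minimality of $m$. So $B'$ spans a finite-dimensional $k(a)$-subspace of $Q$. The same is then true of $A$, since $A\subseteq B'y^{-1}$ for any nonzero $y\in B'$.

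Right multiplication by a nonzero element of $A$ is an injective, and hence bijective, endomorphism of the space $k(a)A$. It follows that $k(a)A=Q$. Thus $Q$ is finite-dimensional over $k(a)$, and a fortiori over the field $Z(a)$. As $Z(a)$ is finite over both $Z$ and $k(a)$, we see that $\dim_ZQ<\infty$ and that $Z$ has transcendence degree one over $k$. By Tsen's theorem, such a field has no nontrivial finite-dimensional central division algebras (see \cite{Se}, Chapter~II, Section~3). So $Q=Z$, contrary to the assumption that $A$ is noncommutative.
\end{proof}

Now choose $a,b\in A$ with $c:=ab-ba\neq0$. Since $c$ is algebraic over $Z$, we can write $c^{-1}=\sum\eta_ic^i$ with $\eta_i\in Z$. By \eqref{denom}, there is a nonzero ideal $B$ with $\eta_iB\subseteq A$ for all $i$. Then
\begin{equation}
\label{bound}
B\subseteq cA\ .
\end{equation}
By Lemma~\ref{Lcom}, there are $z_1,\ldots,z_n\in B$ which commute with $a$ and are linearly independent over $k[a]$. Fix $0\neq w\in B$. The elements $z_iw$ are also independent over $k[a]$. So, by Lemma~\ref{Leig}, for all but countably many $\alpha$ the element $f:=a-\alpha$ has the property that
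\begin{equation}
\label{indep}
z_1w,\ldots,z_nw\ \ \mbox{are linearly independent over}\ k\ \mbox{modulo}\ fA\ .
\end{equation}
We claim that $(f;\,z_1b,\ldots,z_nb)$ is then a unimodular family.

Write $z_t:=\sum t_iz_i\in B$, so that $g_t=1+z_tb$. As in the example of Ojanguren and Sridharan \cite{OS}, we look at the commutator of the pair. Since $z_t$ commutes with $f$,
\begin{equation}
\label{comm}
fg_t-g_tf=z_t\,c\ .
\end{equation}
Hence $z_tcA\subseteq fA+g_tA$. By \eqref{bound}, $(z_tb)^2=z_t\,(bz_tb)\in z_tB\subseteq z_tcA$. Therefore
$$
1=g_t\,(1-z_tb)+(z_tb)^2\ \in\ fA+g_tA\ ,
$$
which is \eqref{ax1}.

To verify \eqref{ax2}, fix $t$. Using \eqref{bound}, write $w+bz_tw=cs$ with $s\in A$, and put $y:=z_tw+fs$. By \eqref{comm}, $g_{t'}f\equiv-z_{t'}c$ modulo $fA$ for every $t'\in k^n$. Thus, modulo $fA$,
$$
g_{t'}\,y\ \equiv\ z_tw+z_{t'}bz_tw-z_{t'}cs\ =\ (z_t-z_{t'})\,w\ .
$$
In view of \eqref{indep}, $y$ belongs to $J_{t'}$ if and only if $t'=t$. This proves Theorem~\ref{Tex} in the algebraic case.

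\subsection{The transcendental case}
Assume now that some $a\in A$ is transcendental over $Z$. Then $A$ satisfies no polynomial identity, so by hypothesis it is right Noetherian of finite Krull dimension $d$.

\begin{lemma}
\label{Lfaith}
For all but countably many $\alpha\in k$, the module $A/(a-\alpha)A$ is faithful.
\end{lemma}
\begin{proof}
First, if $w_0,\ldots,w_m\in Q$ satisfy $\sum a^jxw_j=0$ for all $x\in A$, then all $w_j$ vanish. Otherwise Lemma~\ref{Lcen} would apply to the set of all such vectors $(w_j)$ and give a nonzero one with central entries. Taking $x=1$, we would find that $a$ is algebraic over $Z$.

Let $V\subseteq A$ be a subspace with finite basis $v_1,\ldots,v_s$. For $x\in A$, let $S_x$ be the subspace of $k(a)^s$ consisting of all $(p_i)$ with $\sum p_i\,x\,v_i=0$. We have $\bigcap_xS_x=0$. Indeed, given a vector in this intersection, we may clear denominators and write $p_i=\sum_j\gamma_{ij}a^j$ with $\gamma_{ij}\in k$. The previous paragraph then shows that $\sum_i\gamma_{ij}v_i=0$ for all $j$.

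Hence $S_{x_1}\cap\ldots\cap S_{x_l}=0$ for some $x_1,\ldots,x_l\in A$. This means that the $s$ vectors $(x_1v_i,\ldots,x_lv_i)\in A^l$ are independent over $k[a]$. By Lemma~\ref{Leig}, for all but countably many $\alpha$ they are independent over $k$ modulo $(a-\alpha)A^l$. For these $\alpha$, no nonzero element of $V$ annihilates $A/(a-\alpha)A$. Since $A$ is a countable union of subspaces like $V$, the lemma follows.
\end{proof}

Fix $f=a-\alpha$ such that $M:=A/fA$ is faithful, and put $N:=n+d+1$. We will use Proposition~\ref{Pgen} twice: first to find an ideal outside which $M$ is small, and then to construct the family.

For the first application take $\U=\{0\}$, with $A$ itself as the ideal. By the Ore condition, every element of every $M^r$ has nonzero annihilator, so \eqref{small} holds with any exponent. Starting from the empty tuple and extending it $N+1$ times, we obtain $\bv\in M^{N+1}$ with $\delta(F(\bv))=-1$. By Lemma~\ref{Ldim}$(b)$, the annihilator $I$ of $F(\bv)$ is nonzero.

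From now on let $\U$ be the set of primes not containing $I$, and define $\delta$ relative to this set. It is closed downwards and contains $0$. For $P\in\U$ and an $A/P$-module $X$, let $\rk(X)$ be the length of the localization of $X$ over the Goldie quotient ring of $A/P$. This function is additive on short exact sequences. In the exact sequence
$$
A/P\to(M/MP)^{N+1}\to F(\bv)/F(\bv)P\to0\ ,
$$
the last term is killed by a nonzero ideal of $A/P$, hence by a regular element, and so has rank zero. Thus $(N+1)\,\rk(M/MP)\leq\rk(A/P)$. Since $\rk(A/P)>0$, it follows that $N\,\rk(M/MP)<\rk(A/P)$. So \eqref{small} holds. Moreover, $MI\neq0$ because $M$ is faithful.

We can therefore apply Proposition~\ref{Pgen} again, this time starting from the one-term tuple $(\bar1)$, for which $F(\bar1)=0$. As $N-d=n+1$ and $MI=\bar1\cdot I$, we get elements $b_1,\ldots,b_n\in I$ such that
\begin{equation}
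\label{final}
\delta(G)=-1\ ,\quad\mbox{where}\quad G:=F(\bar1,\bar b_1,\ldots,\bar b_n)\ .
\end{equation}
We claim that $(f;b_1,\ldots,b_n)$ is a unimodular family. For $t\in k^n$ define
$$
\pi_t:\ M^{n+1}\to M\ ,\quad(x_0,x_1,\ldots,x_n)\mapsto x_0+t_1x_1+\ldots+t_nx_n\ .
$$
This map is surjective and sends $(\bar1,\bar b_1,\ldots,\bar b_n)$ to $\bar g_t$. Hence $M/\bar g_tA$ is a quotient of $G$.

Suppose that $M/\bar g_tA\neq0$, and let $S$ be a simple quotient of it. By \eqref{final} and Lemma~\ref{Ldim}$(b)$, the annihilator of $S$ is not in $\U$; that is, $SI=0$. Then all the $\bar b_i\in MI$ map to zero in $S$, and hence so does $\bar1=\bar g_t-\sum t_i\bar b_i$. This is impossible, since $\bar1$ generates $M$. We have proved \eqref{ax1}.

Finally, let $t\neq t'$. The vectors $(1,t)$ and $(1,t')$ are linearly independent, so the map $(\pi_t,\pi_{t'}):M^{n+1}\to M^2$ is surjective. Hence $F(\bar g_t,\bar g_{t'})$ is a quotient of $G$, and it has nonzero annihilator by Lemma~\ref{Ldim}$(b)$. If we had $J_t=J_{t'}$, the submodule $(\bar g_t,\bar g_{t'})A$ would meet $0\oplus M$ trivially, and the faithful module $M$ would embed in $F(\bar g_t,\bar g_{t'})$. This contradiction proves \eqref{ax2} and completes the proof of Theorem~\ref{Tex}.

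\section{Non-Cancellation}
\label{Smain}
We now put the preceding results together. Recall that $k$ is an uncountable algebraically closed field.

\begin{theorem}
\label{Tmain}
Let $A$ be a noncommutative domain of countable dimension over $k$. Assume that $A$ is right Noetherian of finite Krull dimension, or that $A$ satisfies a polynomial identity. Then, for every $n\geq1$, there are $f,b_1,\ldots,b_n\in A$ such that the right ideals $J_t$ defined by \eqref{gJ} have the following properties.

$(a)$ $J_t\oplus A\cong A\oplus A$ for all $t\in k^n$.

$(b)$ The map sending $t$ to the isomorphism class of $J_t$ has countable fibres.

\noindent
In particular, $J_t$ is free for only countably many $t$, and $A$ has uncountably many pairwise non-isomorphic stably free right ideals.
\end{theorem}
\begin{proof}
Take a unimodular family given by Theorem~\ref{Tex}. Then $(a)$ is \eqref{stfree}, and $(b)$ is Proposition~\ref{Piso}. By the Ore condition, a nonzero free right ideal is isomorphic to $A$, so the free $J_t$ lie in a single fibre.
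\end{proof}

Together with the commutative case, recalled in the Introduction, this gives

\begin{corollary}
\label{Cchar}
Let $A$ be a finitely generated domain over $k$ which is right Noetherian of finite Krull dimension or satisfies a polynomial identity. Then $A$ is commutative if and only if all its stably free right ideals are free.
\end{corollary}

The free module plays no special role here: cancellation fails for every projective module of rank one.

\begin{corollary}
\label{Cproj}
Let $A$ be a noncommutative right Noetherian domain of finite Krull dimension and of countable dimension over $k$. For every nonzero projective right ideal $L$, there are uncountably many pairwise non-isomorphic right ideals $L'$ such that $L'\oplus L\cong L\oplus L$.
\end{corollary}
\begin{proof}
The algebra $S:=\End_A(L)=\{q\in Q: qL\subseteq L\}$ is a domain of countable dimension. It is noncommutative, because it contains $L$ and every element of $Q$ is a right fraction of elements of $L$. Write $S\cong e\,\mathtt{Mat}_r(A)\,e$ with $e$ idempotent. The map $K\mapsto K\,\mathtt{Mat}_r(A)$ embeds the ordered set of right ideals of $S$ in that of $\mathtt{Mat}_r(A)$. So $S$ is right Noetherian of finite Krull dimension.

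By Theorem~\ref{Tmain}, there are uncountably many non-isomorphic $S$-modules $J$ with $J\oplus S\cong S\oplus S$. The functor $-\otimes_SL$ is fully faithful on finitely generated projective $S$-modules. Hence the modules $L':=J\otimes_SL$ are pairwise non-isomorphic, and they satisfy $L'\oplus L\cong L\oplus L$. Being projective of rank one, they embed in $A$.
\end{proof}

The freedom to choose $\alpha$ in Theorem~\ref{Tex} lets us pass to larger algebras, on which neither the Ore condition nor any chain condition is imposed.

\begin{theorem}
\label{Tover}
Let $R$ be any domain of countable dimension over $k$ which contains a subalgebra $A$ satisfying the hypotheses of Theorem~\ref{Tmain}. Then $R$ has a right ideal $J$ such that $J\oplus R\cong R\oplus R$ and $J\not\cong R$.
\end{theorem}
\begin{proof}
Let $a\in A$ be as in Theorem~\ref{Tex}. By that theorem and Lemma~\ref{Leig}, applied to the $k[a]$-modules $A\subseteq R$, there is a unimodular family $(f;b_1)$ in $A$ such that $A\cap fR=fA$. Put $\tilde J_t:=\{x\in R: g_tx\in fR\}$. Since $fR+g_tR=R$, we have $\tilde J_t\oplus R\cong R\oplus R$, just as in \eqref{stfree}. Furthermore, $\tilde J_t\cap A=J_t$. So the $\tilde J_t$ are pairwise distinct and all contain the element $z$ of \eqref{common}. By Lemma~\ref{Ldiv} with $D=V=W=R$, only countably many of them are principal.
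\end{proof}

\noindent
We end with some remarks on the scope of these results.

1. Suppose that $A$ has an exhaustive filtration $A_0\subseteq A_1\subseteq\ldots$ whose associated graded algebra is a finitely generated commutative domain. Then $A$ is a Noetherian domain of finite Krull dimension (see \cite{MR}, Sections~1.6 and~6.5). Thus Theorem~\ref{Tmain} applies to {\it every} noncommutative filtered deformation of a finitely generated commutative domain, however singular the latter may be.

2. Suppose that $A$ has such a filtration with all $A_i$ finite-dimensional, and that the associated graded algebra is a domain, commutative or not. Then the fibres in Theorem~\ref{Tmain}$(b)$ are finite. Indeed, the degree extends to a homomorphism $Q^\times\to\mathbb{Z}$. In the proof of Proposition~\ref{Piso} we have $qz\in A$ and $z=qx$ with $x\in A$. If $e$ is the degree of $z$, it follows that $|\deg q|\leq e$, so that $q\in A_{2e}\,z^{-1}$ and $x\in A_{2e}$. Now the last statement of Lemma~\ref{Ldiv} applies.

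3. Goodearl and Stafford \cite{GS} proved that a finitely generated complex Dedekind domain is either commutative or simple. Dedekind domains have Krull dimension at most one. So, by Corollary~\ref{Cproj}, in the noncommutative case every stable isomorphism class of nonzero right ideals splits into uncountably many isomorphism classes. In this respect the first Weyl algebra is typical.

4. None of the hypotheses on $k$ and on $\dim_kA$ can be omitted. Each of the following is a noncommutative principal ideal domain violating exactly one of them: the polynomial ring over the quaternions, as an algebra over $\mathbb{R}$; the ring of differential operators $\overline{\mathbb{Q}}(x)[d/dx]$, over $\overline{\mathbb{Q}}$; and $\C(x)[d/dx]$, over $\C$. Some finiteness condition is also needed, since all right ideals of a free algebra are free (see \cite{C}). The algebra $\mathtt{Mat}_2(k)$ shows that ``domain'' cannot be weakened to ``prime ring''. Nor is there an analogue in higher rank: over the complex Weyl algebras, finitely generated projective modules of rank at least two are free (see \cite{S2}, Theorem~3.6).

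5. Finiteness of the Krull dimension enters only through the descending induction in Proposition~\ref{Pgen}. We do not know whether Theorem~\ref{Tmain} holds for right Noetherian domains without this assumption.

\end{document}
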